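\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\LP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vin}{v^{\mathrm{in}}}
\newcommand{\wapp}{w^{\mathrm{app}}}

\begin{document}
\title[Regularization by additive noise]{Regularization by additive noise of the three-dimensional magnetohydrodynamics system and Navier-Stokes equations}
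\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that additive noise regularizes the three-dimensional magnetohydrodynamics system and Navier-Stokes equations, with full Laplacians, with probability arbitrarily close to one. Given $T>0$ and any ball in $H^{\alpha}(\mathbb{T}^{3})$, $\alpha>\frac12$, we construct a Wiener process with finitely many Fourier modes such that, outside one event of small probability, every initial condition in the ball generates a smooth, probabilistically strong solution on $(0,T]$ which is unique among Leray-Hopf solutions. If the modes of the noise may be switched off at deterministic times, the solutions are global. The proof derives eddy viscosity from the equations themselves and iterates it over finitely many scales.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation from physics and mathematics}
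A fluid that is stirred at small scales is expected to behave at large scales as if it were more viscous and, if it conducts electricity, more resistive. Physicists have computed these eddy coefficients perturbatively for the Navier-Stokes (NS) equations \cite{FNS77,K76} and the magnetohydrodynamics (MHD) system \cite{FSP82} under an additive random force. Mathematicians have studied the same models with a different hope: that the random force might supply the regularity and uniqueness missing from the deterministic theory (see \cite{DD03,F11,FR08}). We show that the first effect can be used to obtain the second, for arbitrarily large data and with arbitrarily high probability.

\subsection{Previous works}
On $\mathbb{T}^{3}=(\mathbb{R}/2\pi\mathbb{Z})^{3}$ we consider mean-zero velocity and magnetic fields $u$ and $b$ that solve
\begin{subequations}\label{MHD}
\begin{align}
&du+[-\nu_{1}\Delta u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla\pi]dt=dB_{1}, &&\nabla\cdot u=0,\\
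&db+[-\nu_{2}\Delta b+(u\cdot\nabla)b-(b\cdot\nabla)u]dt=dB_{2}, &&\nabla\cdot b=0,
\end{align}
\end{subequations}
where $\nu_{1},\nu_{2}>0$. The NS equations are the case $b\equiv0$, $B_{2}\equiv0$. We set $v\triangleq(u,b)$ and $W\triangleq(B_{1},B_{2})$, eliminate the pressure, and write \eqref{MHD} as $dv+[\cA_{0}v+\mathcal{N}(v)]dt=dW$, with $\cA_{0}$ the diffusion and $\mathcal{N}$ the nonlinearity.

\begin{define}\label{def:LH}
Let $W$ be a continuous path, starting from $0$, in a finite-dimensional space of mean-zero divergence-free trigonometric polynomials. A distributional solution $v\in C_{\mathrm{weak}}([0,T];L^{2})\cap L^{2}(0,T;H^{1})$ of \eqref{MHD} with $v(0)=\vin$ is a Leray-Hopf solution if for all $t\in[0,T]$
\begin{equation}\label{energy}
\frac12\|v(t)-W(t)\|_{L^{2}}^{2}+\int_{0}^{t}\langle\cA_{0}v,v-W\rangle ds\le\frac12\|\vin\|_{L^{2}}^{2}+\int_{0}^{t}\langle\mathcal{N}(v),W\rangle ds
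\end{equation}
(cf.\ \cite{FR02}). A Leray-Hopf martingale solution is a pair $(v,W)$ on some probability space, where $W$ has the prescribed law and almost every path of $v$ is a Leray-Hopf solution. A solution is probabilistically strong if it is adapted to the filtration of $W$.
\end{define}

Many recent results show what noise cannot do. Without the energy inequality, convex integration gives non-uniqueness in law for the NS equations (Hofmanov\'a, Zhu and Zhu \cite{HZZ19}) and for the MHD system (Yamazaki \cite{Y21} for diffusion weaker than a Laplacian; see \cite{CLZ24,Y24} for stronger diffusion). Leray-Hopf solutions are not unique in the presence of a singular force, with or without noise \cite{ABC22,BJLZ23,HZZ23}, nor in the unforced deterministic case from singular data \cite{CIJP26,HQSZ26,HWY25}. None of these works decides whether additive noise can help Leray-Hopf solutions that start from large regular data. As \cite[Rem.~1.1]{Y21} recalls, uniqueness in law and the existence of probabilistically strong solutions were the central questions in this class.

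On the positive side, non-degenerate additive noise yields strong Feller Markov selections \cite{DD03,FR08}. Controllability \cite{S06} shows that a given solution stays regular with a positive probability, which may be very small. Regularity with high probability is known for noise of \emph{transport} type: Flandoli and Luo \cite{FL21} proved it for the NS equations in vorticity form, and Luo \cite{L23} for the MHD system; see also Agresti \cite{A26}. Chen \cite{C26} considers noise of additive type combined with a small linear multiplicative noise. Transport noise has been derived from additive noise in two-scale models \cite{DP22,FP22}, where the small scales obey a separate, strongly damped equation. An enhanced viscosity has been found for the Gaussian fluctuations of a regularized two-dimensional equation in equilibrium \cite{CK24}.

\begin{remark}\label{rem:obstacles}
Additive noise influences the large scales only through the flow it creates, and a wave of frequency $N$ must have amplitude of order $N$ to matter. This causes three difficulties.
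\begin{enumerate}
\item The energy of the solution is of order $N^{2}$, and the energy estimate for perturbations allows a growth rate of order $N^{2}$.
\item Small-scale flows do destabilize the large scales, through effects of alpha type \cite{FSS87} and through negative eddy viscosity \cite{DF91,MS61}.
\item A unit time interval contains about $N^{2}$ correlation times. A Gaussian wave therefore reaches Reynolds numbers of order $\sqrt{\log N}$, however small its typical Reynolds number is.
\end{enumerate}
\end{remark}

We force one standing plane wave at a time. Such a wave is an exact solution even during the excursions in (3), and its parity removes the effects of alpha type. We bound the linearized evolution around it uniformly in $N$ and show that, as $N\to\infty$, the wave changes the diffusion operator by a small explicit amount and leaves the nonlinearity unchanged. The change may be negative in some directions, but its average over the direction of the wave is positive. Finitely many waves at well-separated frequencies then make the effective diffusion as large as we wish.

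Several of these ideas have precedents. Obtaining regularity from a limit equation with large viscosity is the strategy of \cite{FL21}. The two-scale expansion and the role of parity appear formally in \cite{DF91}. Iterating over scales is the renormalization picture of \cite{FNS77}, which Armstrong and Vicol \cite{AV25} made rigorous for passive scalars advected by shear flows.

\section{Statement of main results}
All initial conditions and noises are mean-zero and divergence-free. We call a Wiener process \emph{finite} if it takes values in a finite-dimensional space of trigonometric polynomials. Theorems \ref{thm:main}--\ref{thm:eddy} hold for the MHD system, with $B_{1}$ and $B_{2}$ independent, and also for the NS equations, with $B_{1}$ alone.

\begin{theorem}\label{thm:main}
Let $\nu_{1},\nu_{2}>0$, $\alpha>\frac12$, $R,T>0$ and $\kappa\in(0,1)$. There exist a finite Wiener process $W$ and a stopping time $\mathfrak{t}$ with
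\begin{equation}
\mathbf{P}(\{\mathfrak{t}>T\})>\kappa
\end{equation}
such that the following holds for every $\vin$ with $\|\vin\|_{H^{\alpha}}\le R$. The system \eqref{MHD} has a probabilistically strong solution on $[0,\mathfrak{t})$ that is smooth in space for $t>0$. Every Leray-Hopf solution with the same initial condition and the same path $W$ coincides with it on $[0,\mathfrak{t})$. Consequently, the laws on $[0,T]$ of any two Leray-Hopf martingale solutions starting from $\vin$ are at total variation distance less than $1-\kappa$.
\end{theorem}

\begin{theorem}\label{thm:global}
Let $\nu_{1},\nu_{2}>0$, $\alpha>\frac12$, $R>0$ and $\kappa\in(0,1)$. There exist independent finite Wiener processes $W_{1},\dots,W_{J}$ and deterministic times $t_{1},\dots,t_{J}$ such that, for the noise $W(t)=\sum_{j}W_{j}(t\wedge t_{j})$, the conclusions of Theorem \ref{thm:main} hold on $[0,\infty)$, with $\mathbf{P}(\{\mathfrak{t}=\infty\})>\kappa$.
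\end{theorem}

The third result identifies the mechanism. Let $(\nu_{1}(z),\nu_{2}(z))$, $z\ge0$, start from $(\nu_{1},\nu_{2})$ and solve
\begin{equation}\label{flow}
\frac{d\nu_{1}}{dz}=\frac{2}{5\nu_{1}}+\frac{8}{15\nu_{2}},\qquad\frac{d\nu_{2}}{dz}=\frac{4}{3(\nu_{1}+\nu_{2})}.
\end{equation}
For the NS equations, replace \eqref{flow} by $\frac{d\nu_{1}}{dz}=\frac{2}{5\nu_{1}}$, so that $\nu_{1}(z)$ takes every value larger than $\nu_{1}$. We denote by $\Pi_{m}$ the projection onto the frequencies $|\zeta|\le m$.

\begin{theorem}\label{thm:eddy}
Let $\alpha>\frac12$, $z,T,\varepsilon>0$ and $m_{0}\in\mathbb{N}$, and let $\cK$ be a weakly compact subset of $H^{\alpha}$. Suppose that for every $\vin\in\cK$ the regular solution $U$ of the deterministic unforced system with coefficients $\nu_{1}(z),\nu_{2}(z)$ exists on $[0,T]$. Then there exists a finite Wiener process $W$, with $\Pi_{m_{0}}W=0$, such that with probability at least $1-\varepsilon$, for every $\vin\in\cK$, the regular solution $v$ of \eqref{MHD} exists on $[0,T]$ and
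\begin{equation}
\|\Pi_{m_{0}}(v-U)\|_{L^{2}(0,T;L^{\infty})}\le\varepsilon.
\end{equation}
\end{theorem}

Regular solutions are defined in Section \ref{sec:notation}.

\begin{remark}
To our knowledge, Theorems \ref{thm:main}--\ref{thm:global} are the first results on $\mathbb{T}^{3}$ in which purely additive noise gives regularity with high probability for large data of the three-dimensional NS equations or MHD system. Neither the nonlinearity nor the diffusion is modified, and the exceptional event is the same for all initial conditions in the ball. The range $\alpha>\frac12$ is the whole subcritical range.

The limitations are as follows. The noise is large in $L^{2}$. As in \cite{FL21}, it depends on $R$, $\kappa$ and the viscosities, and in Theorem \ref{thm:main} also on $T$. We do not prove almost sure uniqueness, and we do not treat diffusion weaker than a Laplacian.
\end{remark}

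Section \ref{sec:prelim} introduces a class of diffusion operators that is stable under the addition of eddy viscosity. Section \ref{sec:proofs} deduces the theorems from Proposition \ref{prop:step}, which describes the effect of one wave, and then proves that proposition. The Appendix contains the local theory and the computation leading to \eqref{flow}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and assumptions}\label{sec:notation}
We treat both systems at once. Either $d=6$ and $v=(u,b)$, or $d=3$, $v=u$, and everything involving $b$ is to be deleted. For $\zeta\in\mathbb{R}^{3}\setminus\{0\}$, let $\LP(\zeta)$ be the orthogonal projection of $\mathbb{R}^{d}$ onto
\[
E_{\zeta}\triangleq\{(u,b):\zeta\cdot u=\zeta\cdot b=0\},
\]
and let $\LP(0)\triangleq0$. Linear and bilinear maps are extended to complex vectors. For $X=(u,b)$ and $X'=(u',b')$ we define the symmetric bilinear map
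\begin{equation}\label{q}
q(\zeta)[X,X']\triangleq\begin{pmatrix}(\zeta\cdot u)u'+(\zeta\cdot u')u-(\zeta\cdot b)b'-(\zeta\cdot b')b\\ (\zeta\cdot u)b'+(\zeta\cdot u')b-(\zeta\cdot b)u'-(\zeta\cdot b')u\end{pmatrix}
\end{equation}
and
\[
\widehat{\cB(f,g)}(\zeta)\triangleq i\LP(\zeta)\sum_{\zeta'}q(\zeta)[\hat f(\zeta'),\hat g(\zeta-\zeta')],
\]
so that $\mathcal{N}(v)=\frac12\cB(v,v)$. For a fixed $k\ne0$ and $X'\in E_{k}$ we have
\begin{equation}\label{D}
q(k)[X,X']=D(X)X',\qquad D(X)\triangleq\begin{pmatrix}k\cdot u&-k\cdot b\\-k\cdot b&k\cdot u\end{pmatrix}.
\end{equation}
For real $X$, the map $D(X)$ is symmetric on $E_{k}$. It vanishes if $X\in E_{k}$.

Let $\cS$ be the finite-dimensional real vector space of symbols $\cA(\zeta)=\LP(\zeta)C(\zeta)\LP(\zeta)$, where $C$ is a matrix of real quadratic forms in $\zeta$ that is block diagonal with respect to $(u,b)$. We identify $\cA$ with the corresponding Fourier multiplier and set
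\[
c_{0}(\cA)\triangleq\min\{X\cdot\cA(\zeta)X:\ X\in E_{\zeta},\ |X|=|\zeta|=1\},\qquad\cS_{+}\triangleq\{\cA\in\cS:c_{0}(\cA)>0\}.
\]
For $\cA\in\cS_{+}$ we have $|e^{-t\cA(\zeta)}\LP(\zeta)|\le e^{-c_{0}t|\zeta|^{2}}$. We denote by $\cA^{z}$ the symbol $|\zeta|^{2}\mathrm{diag}(\nu_{1}(z),\nu_{2}(z))\LP(\zeta)$; thus $\cA^{0}=\cA_{0}$.

As in \cite{LL11}, we work in Fourier-$\ell^{1}$ spaces. For $\vartheta\in[0,1]$, let $\cX^{-\vartheta}$ be the space of mean-zero divergence-free fields for which
\[
\|f\|_{-\vartheta}\triangleq\sum_{\zeta\ne0}|\zeta|^{-\vartheta}|\hat f(\zeta)|<\infty.
\]
We write $\|f\|\triangleq\|f\|_{0}$, which dominates $\|f\|_{L^{\infty}}$, and note that
\begin{equation}\label{bilinear}
\|\cB(f,g)\|_{-1}\le C\|f\|\|g\|.
\end{equation}
Let $\cT_{m}\triangleq\Pi_{m}\cX^{0}$. We fix $\theta\in(0,1)$ with $\alpha+\theta>\frac32$. By the Cauchy-Schwarz inequality, $H^{\alpha}$ embeds compactly into $\cX^{-\theta}$. Let $\cY_{T}$ be the space of $v$ such that $t^{\theta/2}v\in C([0,T];\cX^{0})$ vanishes at $t=0$, with norm $\sup_{t}t^{\theta/2}\|v(t)\|$.

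For $\cA\in\cS_{+}$, $\vin\in\cX^{-\theta}$ and $W\in C([0,T];\cT_{m})$ with $W(0)=0$, we consider
\begin{equation}\label{general}
dv+[\cA v+\tfrac12\cB(v,v)]dt=dW,\qquad v(0)=\vin.
\end{equation}
A \emph{regular solution} on $[0,T]$ is a mild solution in $\cY_{T}$. If one exists, we say that the pair $(\vin,W)$ is \emph{$\cA$-regular on $[0,T]$}. The following facts are standard and are recalled in the Appendix.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Equation \eqref{general} has a unique maximal regular solution. It is smooth in space for $t>0$ and can be continued as long as $\|v(t)\|$ stays bounded. The triples $(\cA,\vin,W)$ that are regular on $[0,T]$ form an open set, on which $v\in\cY_{T}$ depends continuously on the triple.
\item There exists $c_{*}=c_{*}(\theta)>0$ such that if $W\equiv0$ and $\|\vin\|_{-\theta}\le c_{*}c_{0}$, where $c_{0}=c_{0}(\cA)$, then $v$ is global and $\|v(t)\|\le Cc_{0}(c_{0}t)^{-\theta/2}e^{-c_{0}t/4}$.
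\item If $\cA=\cA_{0}$ and $\vin\in H^{\alpha}$, then a regular solution is a Leray-Hopf solution, and every Leray-Hopf solution with the same $(\vin,W)$ coincides with it.
\end{enumerate}
\end{lemma}

\subsection{Eddy viscosity}
For $\cA\in\cS_{+}$, $\rho\ge0$ and $\zeta\ne0$, we define the bilinear map
\begin{equation}\label{H}
\cH(\rho,\zeta)\triangleq e^{-\rho\cA(\zeta)}\LP(\zeta)q(\zeta).
\end{equation}
It is odd and smooth in $\zeta$. Locally in $\zeta$, it decays exponentially in $\rho$ together with its derivatives. For $k\in\mathbb{R}^{3}\setminus\{0\}$, let $\{e_{j}\}$ be an orthonormal basis of $E_{k}$ and define
\begin{equation}\label{Phi}
\Phi_{k}(\cA)(\xi)X\triangleq2\LP(\xi)\sum_{j}\int_{0}^{\infty}q(\xi)\Big[e^{-\rho\cA(k)}e_{j},\ (\xi\cdot\nabla_{\zeta}\cH)(\rho,k)[e_{j},\LP(\xi)X]\Big]d\rho.
\end{equation}
Apart from the two projections, this expression is quadratic in $\xi$. It is block diagonal because \eqref{q} is equivariant under $(u,b)\mapsto(u,-b)$. Hence $\Phi_{k}(\cA)\in\cS$. Moreover, $\Phi_{k}(\cA)$ is smooth in $(k,\cA)$, and $|k|^{2}\Phi_{k}=\Phi_{k/|k|}$ by homogeneity. We denote by $\bar\Phi$ the average of $\Phi_{k}$ over $k\in\mathbb{S}^{2}$.

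\begin{lemma}\label{lem:average}
We have $\frac{d}{dz}\cA^{z}=\bar\Phi(\cA^{z})$ for all $z\ge0$, and $c_{0}(\cA^{z})\to\infty$ as $z\to\infty$.
\end{lemma}

The proof is a direct computation, given in the Appendix. Next we approximate this flow by small steps, each of which uses a single integer vector.

\begin{lemma}\label{lem:chain}
Let $z>0$, let $\mathcal{C}\subset\cS_{+}$ be a compact neighborhood of $\{\cA^{z'}:0\le z'\le z\}$, and let $\delta_{0}:\mathbb{Z}^{3}\setminus\{0\}\to(0,\infty)$ be any function. For every neighborhood $\mathcal{O}$ of $\cA^{z}$ there exist $J\in\mathbb{N}$, $k_{j}\in\mathbb{Z}^{3}\setminus\{0\}$ and $\delta_{j}\in(0,\delta_{0}(k_{j})]$ such that the symbols
\begin{equation}\label{chain}
\cA_{j+1}\triangleq\cA_{j}+\delta_{j}^{2}\Phi_{k_{j}}(\cA_{j}),\qquad0\le j<J,
\end{equation}
lie in $\mathcal{C}$, and $\cA_{J}\in\mathcal{O}$.
\end{lemma}

\begin{proof}
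Rational directions are dense in $\mathbb{S}^{2}$. Hence, given $\varepsilon>0$, there exist integer vectors $k^{1},\dots,k^{I}$ and weights $\mu_{i}>0$ such that
\[
\Big|\sum_{i}\mu_{i}|k^{i}|^{2}\Phi_{k^{i}}-\bar\Phi\Big|\le\varepsilon\quad\text{on }\mathcal{C}.
\]
Let $h=z/n$. We cycle $n$ times through $k^{1},\dots,k^{I}$, using $\delta^{2}=h\mu_{i}|k^{i}|^{2}$ with $k^{i}$. One cycle maps $\cA$ to $\cA+h\bar\Phi(\cA)+O(h\varepsilon+h^{2})$. Since $\bar\Phi$ is Lipschitz on $\mathcal{C}$, Lemma \ref{lem:average} and the discrete Gronwall inequality show that all iterates stay within $O(\varepsilon+h)$ of the corresponding points of the curve $\cA^{z'}$. It remains to take $\varepsilon$ and then $h$ small.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:eddy}}\label{sec:proofs}

Fix $\cA\in\cS_{+}$, $k\in\mathbb{Z}^{3}\setminus\{0\}$, $\delta\in(0,1]$, $T>0$ and $N\in\mathbb{N}$. Let $\beta$ be a standard Brownian motion in $E_{k}$, and let $G\triangleq(\cA(k)+\cA(k)^{\top})^{1/2}$. We define
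\begin{equation}\label{a}
da=-\cA(k)a\,d\tau+\delta1_{\{\tau\le N^{2}T\}}G\,d\beta,\qquad a(0)=0,
\end{equation}
and
\begin{equation}\label{Z}
\begin{aligned}
Z(t,x)&\triangleq2\cos(Nk\cdot x)\,a(N^{2}t),\\
W_{N}(t,x)&\triangleq2N\delta\cos(Nk\cdot x)\,G\beta(N^{2}(t\wedge T)).
\end{aligned}
\end{equation}
On $[0,T]$, $W_{N}$ is a finite Wiener process whose velocity and magnetic components are independent. The choice of $G$ ensures that, without the cut-off in \eqref{a}, the stationary covariance of $a$ is $\delta^{2}\mathrm{Id}$ on $E_{k}$.

By \eqref{D} we have $\cB(Z,Z)=0$. Therefore $v=NZ+w$ solves \eqref{general} with the forcing path $W+W_{N}$ if and only if
\begin{equation}\label{w}
dw+[\cA w+N\cB(Z,w)+\tfrac12\cB(w,w)]dt=dW,\qquad w(0)=\vin.
\end{equation}

\begin{proposition}\label{prop:step}
Let $\mathcal{C}\subset\cS_{+}$ be compact and $k\in\mathbb{Z}^{3}\setminus\{0\}$. There exists $\delta_{0}=\delta_{0}(\mathcal{C},k,\theta)>0$ with the following property. For $\cA\in\mathcal{C}$ and $\delta\in(0,\delta_{0}]$, the symbol $\cA'\triangleq\cA+\delta^{2}\Phi_{k}(\cA)$ belongs to $\cS_{+}$, and for every $\varepsilon>0$ there exists $\varepsilon_{1}=\varepsilon_{1}(\cA,k,\theta,\varepsilon)>0$ for which the next statement holds.

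Let $T>0$ and $m_{0},m_{1}\in\mathbb{N}$. Let $\mathcal{D}\subset\cX^{-\theta}\times C([0,T];\cT_{m_{1}})$ be a compact set of pairs that are $\cA'$-regular on $[0,T]$, and denote the corresponding solutions by $U$. If $N$ is large enough, then with probability at least $1-\varepsilon$, for every $(\vin,W)\in\mathcal{D}$:
\begin{enumerate}
\item the pair $(\vin,W+W_{N})$ is $\cA$-regular on $[0,T]$, and its solution $v$ satisfies
\[
\|\Pi_{m_{0}}(v-U)\|_{L^{2}(0,T;\cX^{0})}\le\varepsilon;
\]
\item if $\|U(T)\|\le\varepsilon_{1}$ and $W$ is extended as a constant after time $T$, then $v$ extends to $[0,T+1]$ and $\|v(T+1)\|\le c_{*}c_{0}(\cA)$.
\end{enumerate}
\end{proposition}

We first prove the theorems, assuming Proposition \ref{prop:step}.

\begin{proof}[Proof of Theorem \ref{thm:eddy}]
The set $\cK$ is compact in $\cX^{-\theta}$. By Lemma \ref{lem:local}(1), there is a neighborhood $\mathcal{O}$ of $\cA^{z}$ such that, for $\cA\in\mathcal{O}$ and $\vin\in\cK$, the pair $(\vin,0)$ is $\cA$-regular on $[0,T]$ and its solution is within $\varepsilon/2$ of $U$ in $L^{2}(0,T;\cX^{0})$. We take the chain \eqref{chain}, with the function $\delta_{0}$ of Proposition \ref{prop:step}, and set $\varepsilon'\triangleq\varepsilon/(2J)$.

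For $j=J,J-1,\dots,0$ we construct a finite Wiener process $W^{(j)}$ such that, with probability at least $1-2(J-j)\varepsilon'$, for all $\vin\in\cK$ the pair $(\vin,W^{(j)})$ is $\cA_{j}$-regular on $[0,T]$ and its solution $v^{(j)}$ satisfies
\begin{equation}\label{induction}
\|\Pi_{m_{0}}(v^{(j)}-U)\|_{L^{2}(0,T;\cX^{0})}\le\frac{\varepsilon}{2}+(J-j)\varepsilon'.
\end{equation}
We start from $W^{(J)}\triangleq0$. Suppose that $W^{(j+1)}$ has been constructed. The paths with the stated property form a Borel set. By inner regularity, this set has a compact subset $\mathcal{W}$ whose probability is smaller by at most $\varepsilon'$. We apply Proposition \ref{prop:step}(1) with $(\cA_{j},k_{j},\delta_{j},\varepsilon')$, with $\mathcal{D}=\cK\times\mathcal{W}$, and with a Brownian motion $\beta$ independent of $W^{(j+1)}$. For a large $N>m_{0}$, the process $W^{(j)}\triangleq W^{(j+1)}+W_{N}$ has the required property. The theorem follows with $W=W^{(0)}$, extended past time $T$ as a Wiener process.
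\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cK$ be the closed ball of radius $R$ in $H^{\alpha}$. By Lemma \ref{lem:average}, there exists $z$ such that
\begin{equation}\label{largez}
\sup_{\vin\in\cK}\|\vin\|_{-\theta}<c_{*}c_{0}(\cA^{z}).
\end{equation}
By Lemma \ref{lem:local}(2), Theorem \ref{thm:eddy} applies. We use it with $\varepsilon<1-\kappa$ to obtain $W$.

Let $\mathfrak{t}$ be the infimum, over $\vin\in\cK$, of the maximal existence times of the regular solutions. By Lemma \ref{lem:local}(1) and the compactness of $\cK$, the infimum is attained, and $\{\mathfrak{t}>t\}$ is an open set of paths on $[0,t]$. Thus $\mathfrak{t}$ is a stopping time and $\mathbf{P}(\{\mathfrak{t}>T\})>\kappa$. On $\{\mathfrak{t}>t\}$, the solution up to time $t$ is a continuous function of $W|_{[0,t]}$, so it is adapted. Uniqueness among Leray-Hopf solutions is Lemma \ref{lem:local}(3).

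Finally, on $\{\mathfrak{t}>T\}$ every Leray-Hopf martingale solution from $\vin$ equals the same Borel function of its noise. Hence the laws of all such solutions dominate a common measure of mass greater than $\kappa$, which gives the bound in total variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We keep $\cK$ and $z$ from the previous proof, and take a chain \eqref{chain} such that \eqref{largez} also holds with $\cA_{J}$ in place of $\cA^{z}$. Let $\varepsilon'<(1-\kappa)/(2J)$. For $j=J,\dots,0$ we construct a deterministic time $T_{j}$ and a process $W^{(j)}$, constant after $T_{j}$, such that with probability at least $1-2(J-j)\varepsilon'$, for all $\vin\in\cK$ the pair $(\vin,W^{(j)})$ is $\cA_{j}$-regular on $[0,T_{j}]$ and
\begin{equation}\label{smallT}
\|v^{(j)}(T_{j})\|\le c_{*}c_{0}(\cA_{j}).
\end{equation}
For $j=J$ this holds with $W^{(J)}=0$ by Lemma \ref{lem:local}(2).

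Suppose it holds for $j+1$, and let $\varepsilon_{1}=\varepsilon_{1}(\cA_{j},k_{j},\theta,\varepsilon')$. By \eqref{smallT} and Lemma \ref{lem:local}(2), there is a deterministic $T\ge T_{j+1}$ such that, on the same event, $v^{(j+1)}$ is global and $\|v^{(j+1)}(T)\|\le\varepsilon_{1}$. It matters here that $\varepsilon_{1}$ does not depend on $T$. We pass to a compact set of paths as before and apply Proposition \ref{prop:step}(2). Then $W^{(j)}\triangleq W^{(j+1)}+W_{N}$ and $T_{j}\triangleq T+1$ have the required property.

For $j=0$, \eqref{smallT} and Lemma \ref{lem:local}(2) give global existence. The remaining assertions follow as in Theorem \ref{thm:main}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Unless indicated otherwise, the constants $c,C>0$ depend only on $\mathcal{C}$, $k$ and $\theta$. We write $c_{0}=c_{0}(\cA)$.

\subsubsection{Linearized equation}
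Let $S(t,s)$ be the solution operator of
\begin{equation}\label{linear}
\partial_{t}w+\cA w+N\cB(Z,w)=0.
\end{equation}
For $\gamma,\Lambda>0$ we define the continuous functions
\begin{equation}\label{K}
\begin{gathered}
a^{*}(\tau)\triangleq1+\sup_{\sigma\ge0}e^{-\gamma|\tau-\sigma|}|a(\sigma)|,\qquad M(\tau)\triangleq\sup_{0\le\sigma\le\tau}\int_{\sigma}^{\tau}(\Lambda|a|^{2}-\gamma)d\rho,\\
K(t)\triangleq a^{*}(N^{2}t)e^{M(N^{2}t)}.
\end{gathered}
\end{equation}
We have $K\ge1$ and $a^{*}(\sigma)\le e^{\gamma|\tau-\sigma|}a^{*}(\tau)$. The following pathwise estimate is the heart of the proof.

\begin{lemma}\label{lem:linear}
There exist $\gamma\in(0,c_{0}/16]$ and $\Lambda,C>0$, depending only on $\mathcal{C}$ and $k$, such that for all $N$, $0\le s<t$ and $\vartheta\in[0,1]$,
\begin{equation}\label{Sbound}
\|S(t,s)f\|\le CK(t)K(s)(t-s)^{-\vartheta/2}\|f\|_{-\vartheta}.
\end{equation}
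\end{lemma}

\begin{proof}
Because the norms are of $\ell^{1}$ type, we may assume that $f$ is a single Fourier mode. We use the fast times $\tau=N^{2}t$, $\sigma=N^{2}s$ and divide all frequencies by $N$. Equation \eqref{linear} then couples only the frequencies in a set $\xi+k\mathbb{Z}$. We choose $\xi$ to be a point of this set closest to the origin and put $\ell\triangleq|\xi|$, so that
\begin{equation}\label{fiber}
|\xi+nk|\ge\max\{\ell,|n||k|/2\}.
\end{equation}
The Fourier coefficients $w_{n}\in E_{\xi+nk}$ satisfy
\begin{equation}\label{ode}
\dot w_{n}=-\tilde\cA(\xi+nk)w_{n}-i\sum_{\pm}L_{\pm}(\xi+nk)w_{n\mp1},
\end{equation}
where
\[
\tilde\cA(\zeta)\triangleq\cA(\zeta)+c_{0}|\zeta|^{2}(\mathrm{Id}-\LP(\zeta)),\qquad L_{\pm}(\zeta)X\triangleq\LP(\zeta)q(\zeta)[a,\LP(\zeta\mp k)X].
\]
The matrix $\tilde\cA(\zeta)$ is coercive on all of $\mathbb{C}^{d}$, with constant $c_{0}|\zeta|^{2}$.

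Each three-dimensional component $a'$ of $a$ satisfies $(\xi+nk)\cdot a'=\xi\cdot a'$. If $n'=n\mp1\ne0$, then each component $X'$ of a vector in $E_{\xi+n'k}$ satisfies $(\xi+nk)\cdot X'=\pm k\cdot X'=\mp\xi\cdot X'/n'$. It follows from \eqref{q} that
\begin{equation}\label{null}
|L_{\pm}(\xi+nk)|\le\begin{cases}C|a|\ell&\text{if }n\mp1\ne0,\\ C|a|(1+\ell)&\text{if }n\mp1=0.\end{cases}
\end{equation}
In particular, the coupling in \eqref{ode} is bounded and of nearest-neighbor type, so $w_{n}$ decays rapidly in $n$. This justifies the differential inequalities below, which hold almost everywhere.

\emph{Step 1.} We claim that, with $\bar\ell\triangleq\min\{\ell,\frac12\}$, for all $\sigma\le\tau$,
\begin{equation}\label{basic}
\|w(\tau)\|\le Ca^{*}(\tau)e^{M(\tau)}e^{-\gamma\bar\ell^{2}(\tau-\sigma)}\|w(\sigma)\|.
\end{equation}
If $\ell\ge\frac12$, then \eqref{fiber}--\eqref{null} give
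\[
\tfrac{d}{d\tau}\|w\|\le(-c_{0}\ell^{2}+C|a|\ell)\|w\|\le(\Lambda|a|^{2}-2\gamma)\|w\|
\]
for $\gamma\le c_{0}/16$ and $\Lambda$ large. This implies \eqref{basic}.

Now let $\ell<\frac12$. We introduce the even parts $p_{n}\triangleq w_{n}+w_{-n}$, $n\ge1$, and the quantities
\[
y_{0}\triangleq|w_{0}|,\qquad y_{1}\triangleq\sum_{n\ge1}|p_{n}|,\qquad y_{2}\triangleq\sum_{n\ne0}|w_{n}|,\qquad y_{3}\triangleq\sum_{n\ne0}n^{2}|w_{n}|.
\]
The mode $w_{0}$ feels only the even part, since $\dot w_{0}=-\cA(\xi)w_{0}-i\LP(\xi)q(\xi)[a,p_{1}]$. Together with \eqref{null}, this gives
\begin{equation}\label{y02}
\dot y_{0}\le-c\ell^{2}y_{0}+C|a|\ell y_{1},\qquad\dot y_{2}\le-cy_{3}+C|a|\ell y_{2}+C|a|y_{0}.
\end{equation}
Since $\tilde\cA(-\zeta)=\tilde\cA(\zeta)$ and $L_{\pm}(-\zeta)=-L_{\mp}(\zeta)$, we have for $n\ge1$
\begin{align*}
\dot p_{n}={}&-\tilde\cA(nk+\xi)p_{n}+[\tilde\cA(nk+\xi)-\tilde\cA(nk-\xi)]w_{-n}\\
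&-i\sum_{\pm}\big[L_{\pm}(nk+\xi)w_{n\mp1}-L_{\pm}(nk-\xi)w_{-(n\mp1)}\big].
\end{align*}
The difference of the two matrices $\tilde\cA$ is $O(\ell n)$, and $\sum_{n}|n||w_{n}|\le\sqrt{y_{2}y_{3}}$.

If $n\mp1\ne0$, the function $\xi\mapsto L_{\pm}(nk+\xi)$ vanishes at $\xi=0$ by \eqref{null}. Its second derivatives are $O(|a|)$ on $\{|\xi|\le\frac12\}$, uniformly in $n$. Hence $L_{\pm}(nk-\xi)=-L_{\pm}(nk+\xi)+O(|a|\ell^{2})$, and the corresponding bracket equals
\[
L_{\pm}(nk+\xi)p_{n\mp1}+O(|a|\ell^{2}|w_{-(n\mp1)}|).
\]
The remaining bracket is $[L_{+}(k+\xi)-L_{+}(k-\xi)]w_{0}$. It is $O(|a|\ell y_{0})$ because $\LP(\pm\xi)w_{0}=w_{0}$. We conclude that
\begin{equation}\label{y1}
\dot y_{1}\le-cy_{1}+C\ell\sqrt{y_{2}y_{3}}+C|a|\ell(y_{0}+y_{1}+\ell y_{2}).
\end{equation}

Set $Q\triangleq y_{0}^{2}+y_{1}^{2}+C_{1}\ell^{2}y_{2}^{2}$. We take $C_{1}$ so large that the term $C\ell y_{1}\sqrt{y_{2}y_{3}}$ coming from \eqref{y1} is at most $\frac{c}{2}(y_{1}^{2}+C_{1}\ell^{2}y_{2}y_{3})$. Using $y_{3}\ge y_{2}$ and then Young's inequality, we obtain from \eqref{y02}--\eqref{y1}
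\begin{align*}
\dot Q&\le-c(\ell^{2}y_{0}^{2}+y_{1}^{2}+\ell^{2}y_{2}^{2})+C|a|\ell\sqrt{Q}\,(y_{1}+\ell y_{2})\\
&\le2\ell^{2}(\Lambda|a|^{2}-2\gamma)Q,
\end{align*}
after decreasing $\gamma$ and increasing $\Lambda$. In the same way,
\[
\dot y_{2}\le(\ell^{2}\Lambda|a|^{2}-4\gamma)y_{2}+C|a|y_{0}.
\]
Let $F(\tau,\sigma)\triangleq\exp\big(\ell^{2}\int_{\sigma}^{\tau}(\Lambda|a|^{2}-2\gamma)d\rho\big)$. The inequality for $Q$ gives $y_{0}(\rho)\le CF(\rho,\sigma)\|w(\sigma)\|$. The inequality for $y_{2}$ then gives
\[
y_{2}(\tau)\le CF(\tau,\sigma)\Big(1+\int_{\sigma}^{\tau}e^{-2\gamma(\tau-\rho)}|a(\rho)|d\rho\Big)\|w(\sigma)\|.
\]
Since $F(\tau,\sigma)\le e^{M(\tau)}e^{-\gamma\ell^{2}(\tau-\sigma)}$, the claim \eqref{basic} follows.

\emph{Step 2.} Let $w(\sigma)$ be a mode of unit size at the frequency $\zeta_{0}=\xi+n_{0}k$. By \eqref{basic} and interpolation, it suffices to show that
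\begin{equation}\label{smoothing}
\|w(\tau)\|\le CK(t)K(s)|\zeta_{0}|^{-1}(\tau-\sigma)^{-1/2}.
\end{equation}
If $|\zeta_{0}|<\frac12$, then $n_{0}=0$ and $\bar\ell=|\zeta_{0}|$, so \eqref{smoothing} follows from \eqref{basic}.

If $|\zeta_{0}|\ge\frac12$, we subtract the free evolution $e^{-(\tau-\sigma)\cA}w(\sigma)$, which satisfies \eqref{smoothing}. By \eqref{null}, the remainder solves \eqref{ode} with a source of size at most $C|a(\rho)|\ell e^{-c_{0}|\zeta_{0}|^{2}(\rho-\sigma)}$ at time $\rho$. By Duhamel's formula, \eqref{basic} and $\gamma\le c_{0}/16$, the remainder is bounded by
\[
CK(t)a^{*}(\sigma)\,\ell|\zeta_{0}|^{-2}e^{-\gamma\bar\ell^{2}(\tau-\sigma)}.
\]
Finally, $\ell/|\zeta_{0}|\le2\bar\ell$ and $\bar\ell e^{-\gamma\bar\ell^{2}(\tau-\sigma)}\le C(\tau-\sigma)^{-1/2}$. This proves \eqref{smoothing}.
\end{proof}

\subsubsection{Choice of parameters}
We fix $\gamma$ and $\Lambda$ from Lemma \ref{lem:linear} and set $p\triangleq4/(1-\theta)$. We take $\delta_{0}$ so small that $\cA'\in\cS_{+}$ and that the next lemma holds. Although $K$ is not bounded uniformly in $N$, the lemma shows that it is rarely large.

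\begin{lemma}\label{lem:moments}
If $\delta_{0}=\delta_{0}(\mathcal{C},k,\theta)$ is small enough, then $\EE[K(t)^{5p}]\le C$, uniformly in $t\ge0$, $N$, $T$ and $\delta\le\delta_{0}$.
\end{lemma}

\begin{proof}
The process $a$ is centered Gaussian, and $|\EE[a(\tau)a(\sigma)^{\top}]|\le C\delta^{2}e^{-c_{0}|\tau-\sigma|}$. Its suprema over unit intervals have bounded moments of all orders, and hence so does $a^{*}(\tau)$.

On an interval $I$, the covariance operator of $a$ in $L^{2}(I)$ has eigenvalues $\mu_{i}\le C\delta^{2}$ with $\sum_{i}\mu_{i}\le C\delta^{2}|I|$. For small $\delta$ we therefore have
\[
\EE\exp\Big(10p\Lambda\int_{I}|a|^{2}\Big)=\prod_{i}(1-20p\Lambda\mu_{i})^{-1/2}\le e^{C\delta^{2}|I|}.
\]
Consequently,
\[
\EE[e^{10pM(\tau)}]\le\sum_{j\ge0}e^{-10p\gamma j}\,\EE\exp\Big(10p\Lambda\int_{(\tau-j-1)_{+}}^{\tau}|a|^{2}\Big)\le C
\]
if $\delta_{0}$ is small. The Cauchy-Schwarz inequality completes the proof.
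\end{proof}

\subsubsection{Stability}
The next lemma is deterministic.

\begin{lemma}\label{lem:stability}
Given $L,R_{1},T$, there exist $\lambda_{0},C_{2}>0$, independent of $N$, with the following property. Assume that $K(0)+\int_{0}^{T}K^{5p}dt\le L$. Let $\wapp\in\cY_{T}$ solve the equation in \eqref{w} with an additional force $f$, and assume that for some $\lambda\le\lambda_{0}$
\begin{equation}\label{hyp}
\begin{gathered}
\|\wapp(t)\|\le R_{1}t^{-\theta/2}K(t)^{2},\qquad\|f(t)\|_{-1}\le\lambda t^{-\theta}K(t)^{4},\\
\|\vin-\wapp(0)\|_{-\theta}\le\lambda.
\end{gathered}
\end{equation}
Then \eqref{w} has a solution $w\in\cY_{T}$, and
\begin{equation}\label{close}
\|w(t)-\wapp(t)\|\le C_{2}\lambda t^{-\theta/2}K(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be the maximal solution, which exists by Lemma \ref{lem:local}(1). The difference $r\triangleq w-\wapp$ satisfies
\[
r(t)=S(t,0)r(0)-\int_{0}^{t}S(t,s)\big[\cB(\wapp,r)+\tfrac12\cB(r,r)+f\big]ds.
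\]
The function $y(t)\triangleq t^{\theta/2}\|r(t)\|/K(t)$ is continuous and vanishes at $t=0$. As long as $y\le1$, \eqref{Sbound} and \eqref{bilinear} give
\[
y(t)\le CL\lambda+Ct^{\theta/2}\int_{0}^{t}(t-s)^{-1/2}s^{-\theta}K(s)^{5}[(R_{1}+1)y(s)+\lambda]ds.
\]
The conjugate exponent $p'=4/(3+\theta)$ satisfies $p'<2$ and $\theta p'<1$. The norm of $t^{\theta/2}(t-s)^{-1/2}s^{-\theta}$ in $L^{p'}((0,t),ds)$ is therefore $Ct^{(1-\theta)/4}$. By H\"older's inequality,
\[
y(t)^{p}\le C(L,R_{1},T)\Big(\lambda^{p}+\int_{0}^{t}K^{5p}y^{p}ds\Big).
\]
Gronwall's inequality gives $y\le C_{2}\lambda$. If $\lambda_{0}\triangleq1/(2C_{2})$, then $y$ never reaches $1$. Since $K$ is bounded on $[0,T]$, the solution extends to $[0,T]$.
\end{proof}

\subsubsection{Perturbation}
Let $V\in C([0,T];\cT_{m})$ and $N\ge10m$. We add to $V$ the oscillations that the wave induces. In this subsection and the next, we write $\tau=N^{2}t$, $t_{\rho}\triangleq t-\rho/N^{2}$ and $a^{*}=a^{*}(\tau)$. The constants in $\lesssim$ and $O(\cdot)$ may also depend on $m$ and on an upper bound for $\sup_{t}\|V(t)\|$.

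Let $\mathcal{I}[g](t)\triangleq-\int_{0}^{t}e^{-(t-s)\cA}g(s)ds$. We define
\begin{equation}\label{phi}
\begin{gathered}
\phi_{1}\triangleq\mathcal{I}[N\cB(Z,V)],\qquad\phi_{2}\triangleq\mathcal{I}[\cB(V,\phi_{1})],\qquad\phi_{3}\triangleq\mathcal{I}[\Gamma-\Pi_{2m}\Gamma],\\
\text{where}\quad\Gamma\triangleq N\cB(Z,\phi_{1}+\phi_{2})+\tfrac12\cB(\phi_{1},\phi_{1}),
\end{gathered}
\end{equation}
and
\[
\wapp[V]\triangleq V+\phi_{1}+\phi_{2}+\phi_{3}.
\]
The frequencies of $\phi_{1}$ and $\phi_{2}$ lie within $2m$ of $\pm Nk$, and those of $\phi_{3}$ lie within $2m$ of $\pm2Nk$.

On these frequencies, $\mathcal{I}$ gains a factor $CN^{-2}$ for sources bounded by $a^{*}$ or $(a^{*})^{2}$, because $\gamma\le c_{0}/16$. Moreover, \eqref{null} gives $\|\cB(Z,\phi_{j})\|\lesssim a^{*}\|\phi_{j}\|$, without a factor $N$. We obtain successively
\begin{equation}\label{phibounds}
\begin{gathered}
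\|\phi_{1}(t)\|\le Ca^{*}\int_{0}^{\tau}e^{-c_{0}\rho/8}\|V(t_{\rho})\|d\rho,\\
\|\phi_{2}(t)\|\lesssim N^{-1}a^{*},\qquad\|\phi_{3}(t)\|\lesssim N^{-1}(a^{*})^{2}.
\end{gathered}
\end{equation}
The constant $C$ in the first bound does not depend on $m$. Expanding the nonlinearity, we find that $\wapp=\wapp[V]$ satisfies
\begin{multline}\label{residual}
\partial_{t}\wapp+\cA\wapp+N\cB(Z,\wapp)+\tfrac12\cB(\wapp,\wapp)\\
=\partial_{t}V+\cA V+\tfrac12\cB(V,V)+\Pi_{2m}\Gamma+f_{N},
\end{multline}
where
\[
f_{N}\triangleq N\cB(Z,\phi_{3})+\cB\big(V+\phi_{1}+\tfrac12(\phi_{2}+\phi_{3}),\ \phi_{2}+\phi_{3}\big).
\]
The first term of $f_{N}$ is $O((a^{*})^{3})$ in $\cX^{0}$, and its frequencies are at least $N/2$. For the second term we use \eqref{bilinear}. Hence
\begin{equation}\label{fN}
\|f_{N}\|_{-1}\lesssim N^{-1}(a^{*})^{4}.
\end{equation}

\subsubsection{Reynolds stress}
We now compute $\Pi_{2m}\Gamma$, the force that the small scales exert on the large scales. By \eqref{H} and homogeneity, for $|\xi|\le m$,
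\begin{equation}\label{phi1hat}
\hat\phi_{1}(t,\xi\pm Nk)=-i\int_{0}^{\tau}\cH\Big(\rho,\pm k+\frac{\xi}{N}\Big)[a(\tau-\rho),\hat V(t_{\rho},\xi)]d\rho.
\end{equation}
The Fourier coefficient of $N\cB(Z,\phi_{1})$ at $\xi$ is
\[
iN\LP(\xi)q(\xi)[a(\tau),\ \hat\phi_{1}(t,\xi+Nk)+\hat\phi_{1}(t,\xi-Nk)].
\]
Because $\cH$ is odd in $\zeta$, the terms of order $N$ cancel. By Taylor's formula, $\Pi_{2m}N\cB(Z,\phi_{1})=\mathcal{E}_{N}[V]+O(N^{-1}(a^{*})^{2})$, where
\begin{equation}\label{EN}
\widehat{\mathcal{E}_{N}[V]}(t,\xi)\triangleq2\LP(\xi)q(\xi)\Big[a(\tau),\int_{0}^{\tau}(\xi\cdot\nabla_{\zeta}\cH)(\rho,k)[a(\tau-\rho),\hat V(t_{\rho},\xi)]d\rho\Big].
\end{equation}

Next, \eqref{D} gives $\cH(\rho,\pm k)[X,X']=\pm e^{-\rho\cA(k)}D(X)X'$ for $X'\in E_{k}$. We insert this in \eqref{phi1hat} and in the analogous formula for $\phi_{2}$, and obtain
\[
\phi_{1}=2\psi_{1}\sin(Nk\cdot x)+O(N^{-1}a^{*}),\qquad N\phi_{2}=-2\psi_{2}\cos(Nk\cdot x)+O(N^{-1}a^{*}),
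\]
with the $E_{k}$-valued fields
\begin{equation}\label{psi}
\begin{aligned}
\psi_{1}(t,x)&\triangleq\int_{0}^{\tau}e^{-\rho\cA(k)}D(V(t_{\rho},x))\,a(\tau-\rho)\,d\rho,\\
\psi_{2}(t,x)&\triangleq\int_{0}^{\tau}e^{-\rho\cA(k)}D(V(t_{\rho},x))\,\psi_{1}(t_{\rho},x)\,d\rho.
\end{aligned}
\end{equation}
Regarding $a(\tau)$ as a constant field, we conclude that
\begin{equation}\label{RN}
\begin{gathered}
\Pi_{2m}\Gamma=\cR_{N}[V]+O(N^{-1}(a^{*})^{2}),\\
\cR_{N}[V]\triangleq\mathcal{E}_{N}[V]+\cB(\psi_{1},\psi_{1})-2\cB(a(\tau),\psi_{2}).
\end{gathered}
\end{equation}
For $V$ and $V'$ in a bounded subset of $C([0,T];\cT_{m})$, formulas \eqref{EN}--\eqref{psi} show that
\begin{equation}\label{Lip}
\|\cR_{N}[V](t)-\cR_{N}[V'](t)\|\lesssim(a^{*})^{2}\sup_{s\le T}\|V(s)-V'(s)\|.
\end{equation}

\begin{lemma}\label{lem:averaging}
Let $\mathcal{V}\subset C([0,T];\cT_{m})$ be compact. Then, in probability as $N\to\infty$,
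\begin{equation}\label{chi}
\chi_{N}\triangleq\sup_{V\in\mathcal{V}}\ \sup_{t\le T}\Big\|\int_{0}^{t}\big(\cR_{N}[V]-\delta^{2}\Phi_{k}(\cA)V\big)ds\Big\|\to0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Lip} and a finite covering of $\mathcal{V}$, it suffices to treat a single $V$. Since $V$ is uniformly continuous and the kernels decay exponentially, we may replace every earlier value of $V$ in \eqref{EN}--\eqref{psi} by $V(t)$. The resulting error tends to zero in $L^{1}(\Omega\times[0,T])$.

After this replacement, $\cR_{N}[V](t)$ is a finite sum $\sum_{j}g_{j}(t)Y_{j}(N^{2}t)$. The $g_{j}$ are deterministic and continuous. Each $Y_{j}(\tau)$ is a product of two Gaussian variables, each of which is either a component of $a(\tau)$ or an integral of $a(\tau-\rho)$ against an exponentially decaying kernel.

The cut-off in \eqref{a} plays no role for $\tau\le N^{2}T$, so we may remove it. Then $\EE Y_{j}(\tau)$ converges, as $\tau\to\infty$, to its value $\bar Y_{j}$ for the stationary process. By Wick's formula, $|\mathrm{Cov}(Y_{j}(\tau),Y_{j}(\sigma))|\lesssim e^{-c|\tau-\sigma|}$. Hence
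\[
\int_{0}^{t}g_{j}(s)\big(Y_{j}(N^{2}s)-\bar Y_{j}\big)ds\to0\quad\text{in }L^{2}(\Omega)
\]
for each $t$. The integrands are bounded in $L^{2}(\Omega\times[0,T])$, so the convergence in probability is uniform in $t$.

It remains to compute the expectation of $\cR_{N}[V]$ when $a$ is stationary and $V$ is constant in time. We have
\[
\EE[a(\tau)a(\tau-\rho)^{\top}]=\delta^{2}\sum_{j}(e^{-\rho\cA(k)}e_{j})e_{j}^{\top}.
\]
Comparing \eqref{EN} with \eqref{Phi}, we see that the expectation of $\mathcal{E}_{N}[V]$ is $\delta^{2}\Phi_{k}(\cA)V$.

The expectation of the two other terms in \eqref{RN} is a linear function of the matrix field
\[
\Theta(x)\triangleq\EE[\psi_{1}\psi_{1}^{\top}-a\psi_{2}^{\top}-\psi_{2}a^{\top}].
\]
We show that $\Theta=0$. Fix $x$ and write $D=D(V(x))$. In the fast time,
\[
\dot\psi_{1}=-\cA(k)\psi_{1}+Da,\qquad\dot\psi_{2}=-\cA(k)\psi_{2}+D\psi_{1}.
\]
The map $\mathcal{L}Y\triangleq\cA(k)Y+Y\cA(k)^{\top}$ is invertible on matrices over $E_{k}$ and commutes with transposition. By stationarity, $\Sigma\triangleq\EE[\psi_{1}a^{\top}]$ satisfies $\mathcal{L}\Sigma=D\,\EE[aa^{\top}]=\delta^{2}D$. Since $D$ is symmetric, so is $\Sigma$. Using stationarity again, we find
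\[
\mathcal{L}\Theta=D(\Sigma^{\top}-\Sigma)+(\Sigma-\Sigma^{\top})D=0.
\]
Thus $\Theta=0$; that is, the wave leaves the nonlinearity unchanged. This is the reason for our choice of $G$.
\end{proof}

\subsubsection{Conclusion}
We first prove part (1). By Lemma \ref{lem:local}(1), the solutions $U$ form a compact subset of $\cY_{T}$. Let $R_{0}$ bound their norms. By Lemma \ref{lem:moments}, there exists $L$, independent of $N$, such that
\begin{equation}\label{eventL}
K(0)+\int_{0}^{T}\big(K^{5p}+t^{-\theta}K^{2}\big)dt\le L
\end{equation}
with probability at least $1-\varepsilon/3$. We will apply Lemma \ref{lem:stability} with $R_{1}\triangleq C_{3}(R_{0}+1)$, where $C_{3}=C_{3}(\mathcal{C},k,\theta)$ is determined below. We fix $\lambda\le\lambda_{0}(L,R_{1},T)$ so small that $C_{2}\lambda\sqrt{L}\le\varepsilon/2$.

For $m\ge\max\{m_{0},m_{1}\}$, the projection $V\triangleq\Pi_{m}U$ solves
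\begin{equation}\label{Veq}
\partial_{t}V+\cA'V+\tfrac12\cB(V,V)=\partial_{t}W+g,\qquad g\triangleq\tfrac12[\cB(V,V)-\Pi_{m}\cB(U,U)].
\end{equation}
By \eqref{bilinear}, $\|g(t)\|_{-1}\le CR_{0}t^{-\theta}\|U-\Pi_{m/2}U\|_{\cY_{T}}$. The projections $\Pi_{m}$ converge strongly to the identity on $\cY_{T}$ and on $\cX^{-\theta}$, and hence uniformly on compact sets. We can therefore fix $m$ such that, for all pairs in $\mathcal{D}$,
\begin{equation}\label{choicem}
\|g(t)\|_{-1}\le\tfrac{\lambda}{2}t^{-\theta},\qquad\|\vin-\Pi_{m}\vin\|_{-\theta}\le\lambda.
\end{equation}
By \eqref{Veq}, the functions $V$ are bounded and equicontinuous. Let $\mathcal{V}$ be their closure in $C([0,T];\cT_{m})$, and let $\chi_{N}$ be given by \eqref{chi}. By Lemma \ref{lem:averaging}, there are numbers $\eta_{N}\to0$ such that, for large $N$, $\chi_{N}\le\eta_{N}$ with probability at least $1-\varepsilon/3$. We work on the intersection of this event with \eqref{eventL}.

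We absorb the fluctuations of the Reynolds stress by setting
\[
\tilde V(t)\triangleq V(t)-\int_{0}^{t}\big(\cR_{N}[V]-\delta^{2}\Phi_{k}(\cA)V\big)ds\in\cT_{2m}.
\]
Then $\|\tilde V-V\|\le\eta_{N}$. Let $\wapp\triangleq\wapp[\tilde V]$, constructed with $2m$ in place of $m$. By \eqref{residual}, \eqref{fN}, \eqref{RN} and \eqref{Veq}, $\wapp$ solves the equation in \eqref{w} with the additional force
\begin{align*}
f={}&g+\cA(\tilde V-V)+\tfrac12[\cB(\tilde V,\tilde V)-\cB(V,V)]\\
&+\cR_{N}[\tilde V]-\cR_{N}[V]+O(N^{-1}(a^{*})^{4}),
\end{align*}
where the last term is measured in $\cX^{-1}$. By \eqref{Lip} and \eqref{choicem}, $\|f(t)\|_{-1}\le\lambda t^{-\theta}K(t)^{4}$ for large $N$.

For large $N$ we also have $\|\tilde V(t)\|\le(R_{0}+1)t^{-\theta/2}$. The integral $\int_{0}^{\tau}e^{-c_{0}\rho/8}(1-\rho/\tau)^{-\theta/2}d\rho$ is bounded uniformly in $\tau>0$. Hence \eqref{phibounds} gives, for large $N$,
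\[
\|\wapp(t)\|\le C_{3}(R_{0}+1)t^{-\theta/2}K(t)^{2},
\]
with $C_{3}$ independent of $m$. Finally, $\wapp(0)=\Pi_{m}\vin$. Thus \eqref{hyp} holds, and Lemma \ref{lem:stability} shows that $v=NZ+w$ exists on $[0,T]$. For large $N$,
\[
\Pi_{m_{0}}(v-U)=\Pi_{m_{0}}(w-\wapp)+\Pi_{m_{0}}(\tilde V-V).
\]
By \eqref{close} and \eqref{eventL}, its norm in $L^{2}(0,T;\cX^{0})$ is at most $C_{2}\lambda\sqrt{L}+\eta_{N}\sqrt{T}\le\varepsilon$. This proves (1).

We turn to part (2). By Lemma \ref{lem:moments}, there exists $L'$, independent of $N$ and $T$, such that
\[
K(T)+K(T+1)+\int_{T}^{T+1}K^{5p}dt\le L'
\]
with probability at least $1-\varepsilon/3$. We work on this event as well. Given $\varepsilon_{1}>0$, we require in addition that $C_{2}\lambda T^{-\theta/2}\le\varepsilon_{1}$ in the choice of $\lambda$ above.

Suppose that $\|U(T)\|\le\varepsilon_{1}$. By \eqref{close}, \eqref{phibounds} and the equicontinuity of $\mathcal{V}$, we have $\|w(T)\|\le CL'\varepsilon_{1}$ for large $N$. We apply Lemma \ref{lem:stability} on $[T,T+1]$ with $\wapp=0$ and $f=0$. If $\varepsilon_{1}$ is small enough, depending only on $L'$, $\cA$, $k$ and $\theta$, then $w$ extends to $[T,T+1]$ and $\|w(T+1)\|\le c_{*}c_{0}/2$. The wave is not forced after time $T$, so
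\[
\|NZ(T+1)\|\le2Ne^{-c_{0}N^{2}}L'\le c_{*}c_{0}/2
\]
for large $N$. This proves (2) and completes the proof of Proposition \ref{prop:step}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:local}}
A mild solution of \eqref{general} is a fixed point of the map
\[
v\mapsto e^{-t\cA}\vin+W(t)-\int_{0}^{t}e^{-(t-s)\cA}\big[\cA W+\tfrac12\cB(v,v)\big]ds.
\]
Since all frequencies satisfy $|\zeta|\ge1$, we have
\begin{equation}\label{heat}
\|e^{-t\cA}f\|\le C(c_{0}t)^{-\vartheta/2}e^{-c_{0}t/2}\|f\|_{-\vartheta}.
\end{equation}
By \eqref{heat} and \eqref{bilinear}, the bilinear term has norm $O(T^{(1-\theta)/2})$ on $\cY_{T}$. The map is therefore a contraction on a time interval that depends only on $\cA$, $m$ and the sizes of $\vin$ and $W$, and it depends continuously on $(\cA,\vin,W)$. Restarting finitely many times gives the assertions of (1) on existence, continuation and continuous dependence. Repeated use of the smoothing of $e^{-t\cA}$ gives smoothness for $t>0$.

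For (2), we rescale $t$ and $v$ so that $c_{0}=1$. By \eqref{heat}, the bilinear term is bounded for the norm $\sup_{t>0}t^{\theta/2}e^{t/4}\|v(t)\|$, with a constant that depends only on $\theta$. The map is thus a contraction on $(0,\infty)$ for small data.

For (3), let $\bar v$ be the regular solution. The mild formulation gives
\[
\|\bar v(t)\|_{L^{2}}\le C+C\int_{0}^{t}(t-s)^{-1/2}s^{-\theta/2}\|\bar v(s)\|_{L^{2}}ds,
\]
and hence $\bar v\in L^{\infty}_{t}L^{2}_{x}$. Since $\theta<1$, we also have $\bar v\in L^{2}_{t}L^{\infty}_{x}$. Therefore $\mathcal{N}(\bar v)\in L^{2}_{t}H^{-1}_{x}$, so that $\bar v\in C_{t}L^{2}_{x}\cap L^{2}_{t}H^{1}_{x}$ and $\bar v$ satisfies \eqref{energy} with equality.

Let $v$ be any Leray-Hopf solution. We use the classical weak-strong argument \cite{S63,ST83}: add \eqref{energy} for $v$ and for $\bar v$, and subtract the identity for $\langle v-W,\bar v-W\rangle$. All terms that contain $W$ cancel, and we obtain
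\[
\frac12\|(v-\bar v)(t)\|_{L^{2}}^{2}+c_{0}\int_{0}^{t}\|\nabla(v-\bar v)\|_{L^{2}}^{2}ds\le C\int_{0}^{t}\|\bar v\|_{L^{\infty}}\|v-\bar v\|_{L^{2}}\|\nabla(v-\bar v)\|_{L^{2}}ds.
\]
The inequalities of Young and Gronwall give $v=\bar v$. \qed

\subsection{Proof of Lemma \ref{lem:average}}
Let $\cA(\zeta)=|\zeta|^{2}\mathrm{diag}(\nu_{1},\nu_{2})\LP(\zeta)$, with arbitrary $\nu_{1},\nu_{2}>0$. The symbol $\bar\Phi(\cA)$ is block diagonal and $O(3)$-equivariant. It therefore equals $|\xi|^{2}\mathrm{diag}(\varphi_{1},\varphi_{2})\LP(\xi)$ for two numbers $\varphi_{1}$ and $\varphi_{2}$, which we now compute.

Let $\xi,X\in\mathbb{R}^{3}$ be orthonormal, let $|k|=1$, and let $e\perp k$ be a unit vector. We write $\xi_{k}=\xi\cdot k$, $X_{e}=X\cdot e$, and so on. For $\varsigma,\varsigma'\in\{\pm1\}$ and $\nu>0$ we define
\begin{align*}
Y^{\varsigma}_{\nu}&\triangleq\xi\cdot\nabla_{\zeta}\Big\{e^{-\nu\rho|\zeta|^{2}}\LP(\zeta)\big[(\zeta\cdot e)X+\varsigma(\zeta\cdot X)e\big]\Big\}\Big|_{\zeta=k},\\
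h^{\varsigma'}(Y)&\triangleq\xi_{e}(X\cdot Y)+\varsigma'X_{e}(\xi\cdot Y),
\end{align*}
where $\LP$ now acts on $\mathbb{R}^{3}$. Since $(\xi\cdot\nabla\LP)(k)e=-\xi_{e}k$, we have
\[
Y^{\varsigma}_{\nu}=e^{-\nu\rho}\big\{\xi_{e}X-(1+\varsigma)\xi_{e}X_{k}k-2\varsigma\nu\rho\,\xi_{k}X_{k}e\big\}.
\]
Let $\langle\cdot\rangle$ denote the sum over an orthonormal basis $\{e\}$ of $k^{\perp}$, followed by the average over $k\in\mathbb{S}^{2}$. We have $\sum_{e}\xi_{e}^{2}=1-\xi_{k}^{2}$ and $\sum_{e}\xi_{e}X_{e}=-\xi_{k}X_{k}$. The spherical averages of $\xi_{k}^{2}$ and $\xi_{k}^{2}X_{k}^{2}$ are $\frac13$ and $\frac1{15}$. Hence
\[
\langle\xi_{e}^{2}\rangle=\tfrac23,\qquad\langle\xi_{e}^{2}X_{k}^{2}\rangle=\tfrac4{15},\qquad\langle\xi_{e}X_{e}\xi_{k}X_{k}\rangle=-\tfrac1{15},
\]
and consequently
\begin{equation}\label{bracket}
\langle h^{\varsigma'}(Y^{\varsigma}_{\nu})\rangle=e^{-\nu\rho}\Big\{\frac23-\frac{(4-\varsigma')(1+\varsigma)}{15}+\frac{2\varsigma(1+\varsigma')\nu\rho}{15}\Big\}.
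\end{equation}

The basis vectors in \eqref{Phi} have the form $(e,0)$ or $(0,e)$. We apply \eqref{Phi} to $(X,0)$ and take the scalar product with $(X,0)$, and then do the same with $(0,X)$. By \eqref{q} and \eqref{bracket},
\begin{align*}
\varphi_{1}&=2\int_{0}^{\infty}\big[e^{-\nu_{1}\rho}\langle h^{+}(Y^{+}_{\nu_{1}})\rangle+e^{-\nu_{2}\rho}\langle h^{+}(Y^{-}_{\nu_{2}})\rangle\big]d\rho\\
&=2\int_{0}^{\infty}\Big[\frac{4(1+\nu_{1}\rho)}{15}e^{-2\nu_{1}\rho}+\Big(\frac23-\frac{4\nu_{2}\rho}{15}\Big)e^{-2\nu_{2}\rho}\Big]d\rho=\frac{2}{5\nu_{1}}+\frac{8}{15\nu_{2}},\\
\varphi_{2}&=2\int_{0}^{\infty}\big[e^{-\nu_{1}\rho}\langle h^{-}(Y^{-}_{\nu_{2}})\rangle+e^{-\nu_{2}\rho}\langle h^{-}(Y^{+}_{\nu_{1}})\rangle\big]d\rho\\
&=2\int_{0}^{\infty}\Big[\frac23e^{-(\nu_{1}+\nu_{2})\rho}+0\Big]d\rho=\frac{4}{3(\nu_{1}+\nu_{2})}.
\end{align*}
In each line, the first term comes from $(e,0)$ and the second from $(0,e)$. For the NS equations only the first term of $\varphi_{1}$ is present; it agrees with the closure formula of \cite{K76}. Thus $\frac{d}{dz}\cA^{z}=\bar\Phi(\cA^{z})$ is exactly \eqref{flow}.

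Both $\nu_{1}(z)$ and $\nu_{2}(z)$ increase, so their derivatives are bounded and $\nu_{1}(z)+\nu_{2}(z)\le C(1+z)$. By \eqref{flow}, both derivatives are then at least $c/(1+z)$. Hence $c_{0}(\cA^{z})=\min\{\nu_{1}(z),\nu_{2}(z)\}\to\infty$. \qed

\end{document}
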